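\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title{Nonpositive Curvature for $Out(F_n)$:\\ A Proper Action on a CAT(0) Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{nullthm}{Theorem \ref{null}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{com}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\Pos}{\mathcal P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sz}[1]{\|#1\|_{\log}}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction and Outline}

The group $Out(F_n)$ satisfies many of the theorems that hold for linear groups. Two outstanding examples are the Tits Alternative and the Kolchin theorem of Bestvina, Feighn and Handel \cite{bfh1,bfh2}. What it has lacked is the geometry that accompanies a linear group. The group $GL_n(\Z)$ acts properly on a complete nonpositively curved space, the space of inner products on $\mathbb R^n$. For $Out(F_n)$ the classical results in this direction are negative. The group is not linear for $n\ge4$ \cite{fp}. The spine of Outer space has no invariant piecewise Euclidean CAT(0) metric for $n\ge 3$ \cite{br91}. An argument of Gersten \cite{ge}, extended by Bridson \cite{br11}, shows that neither $Aut(F_n)$ for $n\ge3$ nor $Out(F_n)$ for $n\ge4$ acts properly by semisimple isometries on a complete CAT(0) space.

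These results leave open the possibility of a proper action with parabolic isometries, which is the kind of action that $GL_n(\Z)$ has. We construct one. As in \cite[I.8.2]{bh99}, an isometric action is \emph{proper} if every point is the center of a ball $U$ such that $gU$ meets $U$ for only finitely many $g$.

\begin{thm}\label{main}
For every $n\ge2$, the group $Out(F_n)$ acts properly by isometries on a complete separable CAT(0) space $X$.
\end{thm}

The space $X$ is explicit, and it is again a space of inner products. A point of $X$ assigns to each member of a tower of finite covers of the rose an inner product on its first homology and an inner product on a twisted version of its first $\ell^2$-homology. For $n\ge4$ we know of no earlier proper action of $Out(F_n)$ on a complete CAT(0) space.

The space is infinite dimensional and not locally compact. In this setting properness is weaker than \emph{metric properness}, which asks for the same finiteness for every ball. We do not prove metric properness.

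\vskip .2cm
\noindent{\bf Question:} Is the action on $X$ metrically proper? Does $Out(F_n)$ act properly on a complete CAT(0) space of finite dimension?
\vskip .2cm

\begin{cor}\label{consequences}
\begin{enumerate}
\item Every torsion-free subgroup of $Out(F_n)$ is the fundamental group of a complete locally CAT(0) space. This applies to the kernel of $Out(F_n)\to GL_n(\Z/3)$, which has finite index.
\item $Aut(F_n)$ acts properly on a complete CAT(0) space.
\item If $1\to F_n\to E\to Q\to1$ is exact, $n\ge2$, and $Q$ acts properly on a complete CAT(0) space, then so does $E$.
\end{enumerate}
\end{cor}

\begin{proof}
A torsion-free subgroup acts freely and properly on $X$, so the quotient map is a locally isometric covering \cite[I.8.5]{bh99}. The group $Aut(F_n)$ embeds in $Out(F_{n+1})$. The group $E$ embeds in $Aut(F_n)\times Q$, since $F_n$ has trivial center.
\end{proof}

\begin{com}
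The ingredients of the construction have appeared elsewhere. The action on the homology of finite covers was studied by Grunewald and Lubotzky \cite{gl}. The Fox Jacobian acts on $\ell^2$-chains in Clay's computation of $\ell^2$-torsion \cite{clay}. Twisting the coefficients by a representation of the automorphism group is the Long--Moody construction \cite{long}, and the representation we use comes from Morita's crossed homomorphism \cite{mo}. Gong, Wu and Yu \cite{gwy} use infinite dimensional spaces of inner products to study diffeomorphism groups. Their theorem on the Novikov conjecture requires metric properness, so Theorem \ref{main} does not verify its hypothesis.
\end{com}

We prove Theorem \ref{main} in a sequential form. Given $q\in X$, call a sequence $\phi_k\in Out(F_n)$ \emph{null} if $d(\phi_kq,q)\to0$.

\begin{nullthm}
A null sequence takes only finitely many values.
\end{nullthm}

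Here is the plan. In Section \ref{space} we show that a set of automorphisms $\Phi$ with bounded orbits in $X$ satisfies two estimates. For suitable $w\in F_n$, the paths $\Phi(w)$ have bounded diameter in each of a sequence of virtually abelian covers of the rose, and the Fox derivatives of $\Phi(w)$ are bounded in a logarithmic sense as operators on $\ell^2(F_n)$. In Section \ref{determinants} we translate the second estimate into combinatorics. Order $F_n$ by a descending series of normal subgroups with free abelian quotients. An element of $\Z F_n$ is reduced to its largest term by going down the series, and we call a stage at which terms are discarded a \emph{jump}. The logarithmic bound limits the number of jumps.

A single long word may have few jumps. A null sequence offers much more, because every word of bounded length in its late terms moves $q$ very little. In Section \ref{sequences} we take a null sequence with infinitely many values, restrict it to a smallest free factor on which it still has infinitely many values, and choose a maximal invariant free factor system $\A$ of that factor, as in \cite{bfh2}. There are three cases. If $\A$ comes from a one-edge splitting, the automorphisms are twists, and a determinant inequality forces the twisting words to commute and then to be trivial. Otherwise every tail of the sequence generates a group that contains a relatively fully irreducible element. If all factors of $\A$ are cyclic, this already contradicts the bound on diameters. In the remaining case we use the fully irreducible element to split the largest term of a Fox derivative in two (Section \ref{dynamics}). A dimension count over a division ring shows that a short word in the null sequence does the same. This adds a jump at an arbitrarily small cost in displacement, and repeating it gives a contradiction.

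The key statements are Proposition \ref{jumps}, Proposition \ref{estimates} and Proposition \ref{pieces}. Operators are used only in Sections \ref{determinants} and \ref{space}, and train tracks only in Section \ref{dynamics}.

\section{Determinants}\label{determinants}

Throughout, $F=F_n$ has basis $x_1,\dots,x_n$, and $n\ge2$.

\subsection{Log-integrable operators}

Let $\N$ be the group von Neumann algebra of $F$, and let $\Tr$ be its trace, extended to matrices by summing over the diagonal. For a matrix $a$ of operators affiliated with $\N$ put
$$\sz a=\Tr\log(1+|a|).$$
We use only matrices for which this is finite. If $a$ is square, its Fuglede--Kadison determinant is $\Delta(a)=\exp\Tr\log|a|\in[0,\infty)$. We need the following standard facts \cite{hs,dsz,brown}.
\begin{itemize}
\item Both $\sz{a+b}$ and $\sz{ab}$ are at most $\sz a+\sz b$. Multiplication by a contraction does not increase $\sz\cdot$. In particular, a bound for a matrix bounds its entries.
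\item $\Delta$ is multiplicative, $\Delta(a^*)=\Delta(a)$, and $\log\Delta(a)\le\sz a$. The determinant of a triangular matrix is the product of the determinants of its diagonal entries.
\item If $a(z)$ is a polynomial in $z\in\C$ with coefficients in $\N$, then $\log\Delta(a(z))$ is subharmonic or identically $-\infty$.
\end{itemize}
A nontrivial $g\in F$ has the uniform measure on the circle as its spectral measure. So $\Delta(g-1)=1$, and $\sz{(g-1)^{-1}}$ is a finite constant independent of $g$.

\subsection{Leading terms and jumps}

Let $K\le F$ and let $\theta:K\to\Z$ be a homomorphism. For $|z|=1$, the rule $g\mapsto z^{\theta(g)}g$ defines a trace-preserving automorphism of the von Neumann algebra of $K$. An element has \emph{degree} $l$ if these automorphisms multiply it by $z^l$. The following form of Jensen's inequality is familiar from the theory of $L^2$-Alexander torsion \cite{liu,bafh}.

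\begin{lem}\label{leading}
Let $a=\sum_{l=l_0}^{l_1}a_l$, where $a_l$ is bounded and has degree $l$. Then $\Delta(a_{l_0})\le\Delta(a)$ and $\Delta(a_{l_1})\le\Delta(a)$.
\end{lem}

\begin{proof}
The function $\log\Delta(\sum z^{l-l_0}a_l)$ equals $\log\Delta(a)$ on the unit circle and $\log\Delta(a_{l_0})$ at the origin. Apply subharmonicity. For the second inequality replace $\theta$ by $-\theta$.
\end{proof}

Define characteristic subgroups of $F$ by
$$K_0=F,\quad K_{i+1}=K_i^2[K_i,K_i],\qquad N_0=F,\quad N_{i+1}=[K_i,K_i].$$
The $K_i$ are cofinal among the normal subgroups of $2$-power index, and $N_i\le K_i$. So both sequences have trivial intersection. The group $N_i/N_{i+1}$ embeds in $H_1(K_i)$, so it is free abelian of finite rank, and $F/N_i$ is torsion-free. The group $F/N_i$ has a normal free abelian subgroup of $2$-power index, so it is residually a finite $2$-group:
\begin{equation}\label{residual}
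\bigcap_l K_lN_i=N_i.
\end{equation}

Give each $N_i/N_{i+1}$ a lexicographic order. Call $g\in N_i\setminus N_{i+1}$ positive if its image there is positive, and write $g<h$ if $g^{-1}h$ is positive. This is a left-invariant order on $F$, and it induces one on each $F/N_i$.

\begin{defn}
Let $0\ne a\in\Z F$, and let $t$ be the largest element of the support of $a$. An integer $i\ge0$ is a \emph{jump} of $a$ if the support meets $tN_i\setminus tN_{i+1}$.
\end{defn}

\begin{prop}\label{jumps}
Let $0\neq a\in\Z F$. Then $\Delta(a)\ge1$. If $\sz a\le C$, then $a$ has at most $2Ce^{4C}$ jumps.
\end{prop}

\begin{proof}
After multiplying on the left by $t^{-1}$ we may assume that $t=1$. Let $a^{(i)}$ be the part of $a$ supported in $N_i$. Then $a^{(0)}=a$, and $a^{(i)}=\pm1$ for large $i$. The number $i$ is a jump exactly when $a^{(i)}\ne a^{(i+1)}$. Finitely many lexicographically negative vectors are all negative under some integral linear form. So there is a homomorphism $\theta:N_i\to\Z$ for which $a^{(i+1)}$ has degree $0$ and all other terms of $a^{(i)}$ have negative degree. By Lemma \ref{leading}, $\Delta(a^{(i)})\ge\Delta(a^{(i+1)})$. This proves the first statement.

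Put $\mu(b)=\log\Delta(1+bb^*)$, so that $0\le\mu(b)\le2\sz b$. Let $i$ be a jump, and write $b=a^{(i)}$ and $c=a^{(i+1)}$. Consider the rows
$$x=(1,b),\qquad y=(1,c),\qquad w=(-c^*,1).$$
Since $yw^*=0$, the projections $y^*(yy^*)^{-1}y$ and $w^*(ww^*)^{-1}w$ are orthogonal. Each has trace $1$, so their sum is the identity. Therefore
$$\alpha=(xx^*)^{-1/2}xy^*(yy^*)^{-1/2},\qquad \beta=(xx^*)^{-1/2}xw^*(ww^*)^{-1/2}$$
satisfy $\alpha\alpha^*+\beta\beta^*=1$.

The part of top degree of $xy^*=1+bc^*$ is $yy^*$. Lemma \ref{leading} thus gives $\log\Delta(\alpha\alpha^*)\ge\mu(c)-\mu(b)$. Also $xw^*=b-c$ is a nonzero element of $\Z F$, so the first statement gives $\Delta(\beta\beta^*)\ge e^{-\mu(b)-\mu(c)}$. Hence
$$\mu(b)-\mu(c)\ge-\Tr\log(1-\beta\beta^*)\ge\Tr(\beta\beta^*)\ge\Delta(\beta\beta^*)\ge e^{-\mu(b)-\mu(c)}.$$
So $\mu(a^{(i)})$ starts at no more than $2C$, never increases, and drops by at least $e^{-4C}$ at each jump.
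\end{proof}

\subsection{Fox derivatives}

The Fox derivative of $w\in F$ is the row $\partial w=(\partial_1w,\dots,\partial_nw)\in(\Z F)^n$ defined by $w-1=\sum_i\partial_iw\,(x_i-1)$. It is the $1$-chain of the path from $1$ to $w$ in the Cayley tree. We have
$$\partial(vw)=\partial v+v\,\partial w,\qquad \partial(\Phi w)=\Phi(\partial w)J(\Phi),$$
where $\Phi\in Aut(F)$ and $J(\Phi)=(\partial_j\Phi(x_i))_{ij}$. A change of basis multiplies every $\partial w$ on the right by one fixed matrix over $\Z F$. For $u\ne1$ put
$$P(u)=(u-1)^{-1}\partial u.$$
The product rule gives
\begin{equation}\label{conjugate}
P(wuw^{-1})=wP(u)-\partial w.
\end{equation}

\begin{lem}\label{commute}
For every $C$ there is an $m$ with the following property. If $u,v\in F$, and $\sz{\partial w}\le C$ for all words $w$ of length at most $m$ in $u^{\pm1},v^{\pm1}$, then $u$ and $v$ commute.
\end{lem}

\begin{proof}
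Suppose that $H=\langle u,v\rangle$ is free of rank two. Put $c(g)=\partial g-(g-1)P(v)$. Then $c(gh)=c(g)+gc(h)$ and $c(v)=0$.

We first show that $c(u)\ne0$. Otherwise $\partial_ig=(g-1)P_i(v)$ for all $g\in H$ and all $i$. Choose projections $e_k\in\N$ increasing to $1$ such that $P_i(v)e_k$ is bounded. The vectors $P_i(v)e_k\in\ell^2(F)$ are moved a bounded distance by $u$ and by $v$. Since $H$ is nonamenable, their norms are bounded. It follows that $\|\partial g\|_2$ is bounded on $H$. But $\|\partial g\|_2^2$ is the length of $g$.

Choose $i$ with $c_i(u)\ne0$. This operator is the Schur complement of $v-1$ in
$$\begin{pmatrix}v-1&\partial_iv\\ u-1&\partial_iu\end{pmatrix}.$$
The kernel of a matrix over $\Z F$ has integral von Neumann dimension \cite{linnell}, so this matrix is injective. An injective square matrix over $\Z F$ has determinant at least $1$ \cite{schick}. Thus $\Delta(c_i(u))\ge1$.

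Let $\sigma$ be the injective endomorphism of $H$ with $\sigma(u)=u^2vu$ and $\sigma(v)=v$. Put $b=1+u+u^2v$. By the chain rule,
$$c_i(\sigma^k(u))=\sigma^{k-1}(b)\cdots\sigma(b)\,b\,c_i(u).$$
If $g$ and $h$ freely generate a free group, then $\Delta(1+g+h)=2/\sqrt3$ \cite[Theorem 2.3]{ba}. So $\log\Delta(c_i(\sigma^k(u)))\ge k\log(2/\sqrt3)$. On the other hand, if $m$ is at least the length of $\sigma^k(u)$ as a word in $u$ and $v$, then $\sz{c_i(\sigma^k(u))}$ is at most $2C$ plus an absolute constant. This is a contradiction once $k$ is large in terms of $C$.
\end{proof}

\section{The space $X$}\label{space}

\subsection{Spaces of inner products}

Let $M$ be a von Neumann algebra with a faithful normal finite trace. Let $\Pos(M)$ be the set of positive injective affiliated operators $a$ with $\log a\in L^2(M)$, with the metric
$$d(a,b)=\|\log(b^{-1/2}ab^{-1/2})\|_2.$$
This is a complete CAT(0) space, and every invertible $g\in M$ acts on it by the isometry $a\mapsto gag^*$ \cite{al}, \cite[Section 5]{bhl}. It is separable when $L^2(M)$ is. If $M$ is a matrix algebra, it is the usual space of Hermitian inner products.

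Let $Z\ne0$ be a closed subspace of $\ell^2(F)^k$ that is invariant under left multiplication by $F$. The algebra $End_F(Z)$ is a finite factor. Suppose that $T$ is a bounded invertible operator on $Z$, and that $Tg=\Phi(g)T$ for some $\Phi\in Aut(F)$ and all $g\in F$. Then $a\mapsto TaT^*$ is an isometry of $\Pos(End_F(Z))$. Indeed, $|T|$ lies in $End_F(Z)$, and the unitary part of $T$ induces an automorphism of this factor, which must preserve the trace.

\subsection{Twisted $\ell^2$-homology}

Write $[g]$ for the class of $g$ in $H_1(F)$. The image of $J(\Phi)$ over $\Z[H_1(F)]$ is invertible, so its determinant is $\pm k(\Phi)$ for some $k(\Phi)\in H_1(F)$. In additive notation the chain rule reads $k(\Psi\Phi)=\Psi_*k(\Phi)+k(\Psi)$. If $\Phi$ is conjugation by $g$, then
\begin{equation}\label{inner}
J(\Phi)_{ij}=g\,\delta_{ij}+(1-gx_ig^{-1})\partial_jg,
\end{equation}
and the formula for the determinant of a rank one perturbation gives $k(\Phi)=(n-1)[g]$. So with $\kappa=k/(n-1)$ we have a representation of $Aut(F)$ of dimension $n+1$,
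$$\rho(\Phi)=\begin{pmatrix}\Phi_*&\kappa(\Phi)\\0&1\end{pmatrix},
\quad\text{under which conjugation by $g$ acts as}\quad
\rho(g)=\begin{pmatrix}I&[g]\\0&1\end{pmatrix}.$$

Let $\pi:\Z F\to M_{n+1}(\N)$ be the ring homomorphism with $\pi(g)=\rho(g)\otimes g$. An automorphism $\Phi$ acts unitarily on $\ell^2(F)$, and entry by entry on matrices over $\N$. We have
\begin{equation}\label{intertwine}
\Phi(\pi(a))=\rho(\Phi)^{-1}\pi(\Phi a)\rho(\Phi).
\end{equation}
Let $D$ be the column of blocks $\pi(x_i)-1$, and let
$$Z=\{\xi\in\ell^2(F)^{n(n+1)}:\ \xi D=0\},$$
where $\xi$ is a row. This is the first homology of $F$ with coefficients in $\C^{n+1}\otimes\ell^2(F)$. It is nonzero because $n\ge2$. Let $b_\Phi$ be the matrix with blocks $\rho(\Phi)^{-1}\pi(J(\Phi)_{ij})$, and put
$$T_\Phi\xi=\Phi(\xi)\,b_\Phi.$$
By (\ref{intertwine}) and the chain rule, $T_{\Psi\Phi}=T_\Psi T_\Phi$ and $(T_\Phi\xi)D=\Phi(\xi D)\rho(\Phi)^{-1}$. So $T_\Phi$ preserves $Z$, and clearly $T_\Phi g=\Phi(g)T_\Phi$. If $\Phi$ is conjugation by $g$, then (\ref{inner}) gives
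$$T_\Phi\xi=g\big(\xi-\xi D\,\pi(g^{-1}\partial g)\big),$$
which is $g\xi$ for $\xi\in Z$. Hence inner automorphisms act trivially on $\Pos(End_F(Z))$, and $Out(F)$ acts by isometries on
$$Y(F)=\Pos\big(End\,H_1(F;\C)\big)\times\Pos\big(End_F(Z)\big).$$

The construction applies to any nonabelian free group of finite rank with a chosen basis, and in particular to each $K_i$. The group $Aut(F)$ acts on $Y(K_i)$ by restriction, and $Inn(F)$ acts through the finite group $F/K_i$. The fixed set $X_i\subset Y(K_i)$ of this finite group is nonempty, closed and convex, and $Out(F)$ acts on it.

\begin{defn}
Choose points $o_i\in X_i$ and numbers $\epsilon_i>0$ such that $\sum\epsilon_i^2d(o_i,so_i)^2<\infty$ for each $s$ in a finite generating set of $Out(F)$. Let $X$ be the set of sequences $(q_i)\in\prod X_i$ with $\sum\epsilon_i^2d(q_i,o_i)^2<\infty$, with the metric $d(q,q')^2=\sum\epsilon_i^2d(q_i,q_i')^2$.
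\end{defn}

The space $X$ is complete, separable and CAT(0), and $Out(F)$ acts on it by isometries. We let $Aut(F)$ act through $Out(F)$.

\subsection{Bounded sets of automorphisms}

\begin{prop}\label{estimates}
Suppose that $\Omega\subset Aut(F)$ has bounded orbits in $Y(F)$. Let $u$ and $u'$ be nontrivial elements of $[F,F]$. Then:
\begin{enumerate}
\item $\Omega$ has finite image in $GL(H_1(F))$.
\item $\sz{P(\Phi u)-P(\Phi u')}$ is bounded for $\Phi\in\Omega$.
\item For $\Phi\in\Omega$, the image in $H_1(F)$ of the vertex set of the axis of $\Phi(u)$ in the Cayley tree has bounded diameter.
\end{enumerate}
\end{prop}

\begin{proof}
(1) holds because there are finitely many integer matrices of bounded norm. We can therefore write each $\Phi\in\Omega$ as $\Phi'\Phi_0$, where $\Phi_0$ lies in a finite set and $\Phi'_*=I$. The $\Phi'$ again have bounded orbits. Replacing $u,u'$ by their images under $\Phi_0$, we may assume that $\Phi_*=I$ for all $\Phi\in\Omega$.

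(2) Let $p$ be the projection matrix over $\N$ such that right multiplication by $p$ has image $Z$. On $Z$, the operator $T_\Phi$ is a unitary followed by right multiplication by $\Phi(p)b_\Phi$. The numbers $\|\log(T_\Phi T_\Phi^*)\|_2$, computed on $Z$, are bounded by hypothesis. Since the trace is finite, $\sz{\Phi(p)b_\Phi}$ is bounded too.

Consider the row of blocks
$$\zeta=(u-1)^{-1}\pi(\partial u)-(u'-1)^{-1}\pi(\partial u').$$
Since $\pi(u)=uI$ and $\pi(u')=u'I$, we have $\zeta D=I-I=0$. Hence $\zeta=\zeta p$, and there is a constant $C$ such that
$$\sz{\Phi(\zeta)b_\Phi}\le\sz\zeta+\sz{\Phi(p)b_\Phi}\le C$$
for all $\Phi\in\Omega$. Put $U=\Phi(u)$ and $U'=\Phi(u')$. By (\ref{intertwine}) and the chain rule, the $j$th block of $\Phi(\zeta)b_\Phi$ is
\begin{equation}\label{block}
\rho(\Phi)^{-1}\big((U-1)^{-1}\pi(\partial_jU)-(U'-1)^{-1}\pi(\partial_jU')\big).
\end{equation}
Its diagonal entries equal $R=P_j(U)-P_j(U')$. This proves (2).

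(3) Let $\theta:F\to\Z$ be the exponent sum of $x_s$, and take $u'=x_sux_s^{-1}$ above. Fix $j$. Let $L$ be the set of values $\theta(g)$ for which the edge from $g$ to $gx_j$ lies on the axis of $U$. It is finite because $\theta(U)=0$. The corresponding set for $U'$ is $L+1$. The values of $\theta$ on the axis of $U$ form an interval of integers, and each is within $1$ of one of the $n$ sets $L$. So it suffices to bound the diameter of $L$ when $L\ne\emptyset$.

Let $a_l$ and $a'_l$ be the parts of degree $l$ of $\partial_jU$ and $\partial_jU'$. Then $R=\sum_lR_l$, where
$$R_l=(U-1)^{-1}a_l-(U'-1)^{-1}a'_l.$$
The entry of (\ref{block}) in row $s$ and the last column is $\sum_l(l-c)R_l$, where $c$ is the $s$th coordinate of $\kappa(\Phi)$. Its determinant is at most $e^C$. Lemma \ref{leading} applies to this sum after we multiply on the left by
$$\big(1+|U-1|^{-2}+|U'-1|^{-2}\big)^{-1/2},$$
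which has degree $0$ and positive determinant and makes every $R_l$ bounded. So if $l$ is the largest or the smallest index with $R_l\ne0$, then
\begin{equation}\label{extreme}
|l-c|\,\Delta(R_l)\le e^C.
\end{equation}

The quotient of $\Z F$ by $(U-1)\Z F$ is $\Z[\langle U\rangle\backslash F]$. The image of $\partial U$ there is the chain of the embedded circle in the quotient of the Cayley tree by $\langle U\rangle$. Thus $a_l\in(U-1)\Z F$ if and only if $l\notin L$. Likewise $a'_l\in(U'-1)\Z F$ if and only if $l\notin L+1$.

It follows that $(U'-1)R_l\in\Z F$ for all $l>\max L$, and that this element is nonzero for $l=\max L+1$. So the largest index $l$ with $R_l\ne0$ exceeds $\max L$, and it has $\Delta(R_l)\ge1$ by Proposition \ref{jumps}. In the same way $(U-1)R_l\in\Z F$ for all $l\le\min L$, and it is nonzero for $l=\min L$. So the smallest index is at most $\min L$ and also has $\Delta(R_l)\ge1$. By (\ref{extreme}) both indices are within $e^C$ of $c$, and $L$ has diameter at most $2e^C$.
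\end{proof}

From now on, a subset of $Aut(F)$ is \emph{bounded} if it has bounded orbits in $X$. The next two corollaries are all that we will use about $X$. They hold for any basis of $F$.

\begin{cor}\label{axes}
Let $\Omega$ be bounded. Then $\Omega$ has finite image in $GL(H_1(F))$. If $i\ge1$ and $1\ne u\in N_i$, then the axes of the elements $\Phi(u)$, $\Phi\in\Omega$, have images of bounded diameter in the Cayley graph of $F/N_i$.
\end{cor}

\begin{proof}
Apply Proposition \ref{estimates} to $F$ and to $K_{i-1}$. The Cayley trees of $K_{i-1}$ and $F$ are $K_{i-1}$-equivariantly quasiisometric, and such a quasiisometry takes each axis to within a uniformly bounded distance of the corresponding axis.
\end{proof}

\begin{cor}\label{anchored}
Let $\Omega$ be a bounded set of automorphisms that fix two basis elements $x_1$ and $x_2$, and let $w\in F$. Then:
\begin{enumerate}
\item $\sz{\partial\Phi(w)}$ is bounded for $\Phi\in\Omega$.
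\item For each $i$, the initial subwords of the reduced words $\Phi(w)$, $\Phi\in\Omega$, have finite image in $F/N_i$.
\end{enumerate}
\end{cor}

\begin{proof}
Write $W=\Phi(w)$, and let $u=[x_1,x_2]$. By (\ref{conjugate}),
$$\partial W=P(\Phi u)-P(\Phi(wuw^{-1}))+(W-1)P(u).$$
So (1) follows from Proposition \ref{estimates}(2). This uses only that $u$ is a fixed nontrivial commutator, and the conclusion is independent of the basis.

For (2) assume that $w\ne1$ and $i\ge1$, and let $M=[F:K_{i-1}]$. The four elements $[a^M,wb^Mw^{-1}]$ with $a,b\in\{x_1,x_2\}$ lie in $N_i$. Given $\Phi$, choose $a$ and $b$ so that $W$ does not begin with $a^{\pm1}$ and does not end with $b^{\pm1}$. The image of the corresponding element is the cyclically reduced word
$$a^MWb^MW^{-1}a^{-M}Wb^{-M}W^{-1}.$$
Its axis contains a translate of the path from $1$ to $W$. Apply Corollary \ref{axes}.
\end{proof}

\section{The dynamics of fully irreducible automorphisms in covers}\label{dynamics}

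\subsection{Relative train tracks}

Let $B$ be a free group of finite rank at least $3$. We use two facts about its free factor systems. Chains of free factor systems have bounded length, and every set of conjugacy classes or lines is carried by a unique smallest free factor system; see \cite[Section 2.6]{bfh1} and \cite{bfh2}.

Let $\A$ be a proper free factor system of $B$, possibly empty. It is \emph{sporadic} if $\A=\{[A]\}$ with $B=A*\Z$, or if $\A=\{[A],[A']\}$ with $B=A*A'$. An automorphism that preserves $\A$ is \emph{fully irreducible relative to $\A$} if no positive power preserves a proper free factor system strictly larger than $\A$.

\begin{thm}[\cite{gh,hm}]\label{irreducible}
Suppose that $\A$ is not sporadic and that $\Lambda\le Out(B)$ acts trivially on $H_1(B)$. If $\A$ is a maximal proper $\Lambda$-invariant free factor system, then $\Lambda$ contains an element that is fully irreducible relative to $\A$.
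\end{thm}

Here $\Lambda$ need not be finitely generated. The statement combines \cite[Theorem 1]{gh} with the fact that an outer automorphism acting trivially on $H_1(B;\Z/3)$ fixes each of its periodic free factors \cite[Part II, Theorem 3.1]{hm}.

A \emph{Grushko tree} is a minimal simplicial $B$-tree with trivial edge stabilizers whose nontrivial vertex stabilizers are the conjugates of the factors in $\A$. These subgroups, their elements and their fixed vertices are called \emph{peripheral}. We identify the peripheral vertices of all Grushko trees by their stabilizers, so that automorphisms preserving $\A$ permute them.

A \emph{test path} $\gamma$ is either the arc between two distinct peripheral vertices, or the axis of a nonperipheral element that is carried by a proper free factor system containing $\A$. A test path is realized in every Grushko tree, and so is its image $\Psi(\gamma)$ under an automorphism $\Psi$ preserving $\A$.

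\begin{prop}\label{tracks}
Suppose that $\A$ is not sporadic and that $\Psi\in Aut(B)$ is fully irreducible relative to $\A$. After replacing $\Psi$ by a positive power, there are a Grushko tree $S$ and a $\Psi$-equivariant map $f:S\to S$, taking vertices to vertices, with the following properties.
\begin{enumerate}
\item For each edge $E$ and each $k\ge1$, the path $f^k(E)$ is embedded and crosses every orbit of edges at least twice. We call these paths \emph{tiles}.
\item If $\gamma$ is a test path and $\tau$ is a tile, then $\Psi^k(\gamma)\subset S$ contains a translate of $\tau$ for all large $k$.
\item Let $S'$ be a $B$-tree with one orbit of edges, trivial edge stabilizers and no global fixed point, in which $\A$ is elliptic. Let $h$ be an equivariant map from the vertices of $S$ to those of $S'$. Then the distance between the $h$-images of the two endpoints of a tile is unbounded.
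\end{enumerate}
\end{prop}

\begin{proof}
(1) is the existence of a train track representative with primitive transition matrix \cite{bh92,fm}.

For (2), let $T_+$ be the $\mathbb R$-tree obtained from $S$ by iterating $f$ and rescaling. Its point stabilizers are the peripheral subgroups and at most one further conjugacy class of cyclic groups; see \cite{fms} and \cite[Theorem 2.22]{guerch}. That class is $\Psi$-invariant, so it is not carried by a proper free factor system containing $\A$. Thus distinct peripheral subgroups fix distinct points of $T_+$, and the elements in the definition of a test path are hyperbolic in $T_+$. So the length of $\Psi^k(\gamma)$ in $S$, or of a period of it, tends to infinity. This path is a concatenation of boundedly many subpaths of tiles. A long enough subpath of a tile contains a translate of $\tau$.

For (3), consider a leaf of the attracting lamination that is an increasing union of tiles. If it were carried by a vertex group of $S'$, then the smallest free factor system carrying $\A$ and the lamination would be proper, $\Psi$-invariant and larger than $\A$. So the leaf crosses an edge of $S'$. Every segment of the leaf recurs many times in every long tile, and (3) follows by bounded cancellation.
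\end{proof}

We use bounded cancellation in the following form. Let $h$ be an equivariant map from the vertices of $S$ to those of a $B$-tree $T$ with trivial edge stabilizers and finitely many orbits of edges. There is a constant $C_h$ such that, for arcs $\tau\subset\gamma$ in $S$, all but $C_h$ of the edges of $T$ that separate the images of the endpoints of $\tau$ also separate the images of the endpoints of $\gamma$. The reason is that the edges of $S$ whose images cross a given edge of $T$ form a finite set of uniformly bounded diameter.

\subsection{Pieces}

The lamination of a fully irreducible automorphism is not carried by a finitely generated subgroup of infinite index \cite{bfh0}. Relative to $\A$, leaves can stay in a finite part of an infinite cover. The next proposition describes what happens then.

\begin{prop}\label{pieces}
Suppose that $\A$ is not sporadic and that $\Psi\in Aut(B)$ is fully irreducible relative to $\A$. Let $N$ be a $\Psi$-invariant normal subgroup such that $Q=B/N$ is nontrivial and torsion-free and $\Psi$ induces the identity on $Q$. Let $T$ be a Grushko tree and $\gamma$ a test path in $T$.
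\begin{enumerate}
\item If the number of $N$-orbits of edges crossed by $\Psi^k(\gamma)$ is bounded for $k\ge0$, then $N$ meets some peripheral subgroup nontrivially.
\item Suppose that $\gamma$ is an arc and that the arcs $\Psi^k(\gamma)$, $k\ge0$, together cross only finitely many $N$-orbits of edges. If $e$ is an edge of $\gamma$, then some $\Psi^k(\gamma)$ crosses at least two edges of $Ne$.
\end{enumerate}
\end{prop}

\begin{proof}
Pass to a power and take $f:S\to S$ as in Proposition \ref{tracks}. An equivariant map $T\to S$ takes edges to paths of bounded length. So, under either hypothesis, Proposition \ref{tracks}(2) shows that the number of $N$-orbits of edges crossed by a tile is bounded.

\emph{Step 1: a tile cannot contain edges $E$ and $gE$ with $g\notin N$.} Suppose that $f^{l-1}(E_0)$ does. Since $f(E)$ contains a translate of $E_0$ and $\Psi$ is the identity on $Q$, the tile $f^l(E_0)$ contains translates of $E_0$ by two elements with distinct images $y,y'\in Q$. Put $Y=\{y,y'\}$. Then $f^{kl}(E_0)$ crosses at least $|Y^k|$ different $N$-orbits. If $|Y^{k+1}|=|Y^k|$, then $yY^k=y'Y^k$, and $y^{-1}y'$ has finite order. So $|Y^k|$ is unbounded, a contradiction.

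\emph{Step 2: labels.} Fix a tile $\tau_0$. By Step 1 there is a $B$-equivariant function $\lambda$ from the edges of $S$ to $Q$ that is constant on $\tau_0$. By Step 1 again, $\lambda$ is constant on every tile that contains a translate of $\tau_0$. Any tile has a translate inside one of these, so $\lambda$ is constant on every tile. The element $\lambda(E)^{-1}\lambda(f(E))$ depends only on the orbit of $E$, and it is constant along $\tau_0$. Hence there is $c\in Q$ such that
$$\lambda(f(E))=\lambda(E)c\qquad\text{for all edges }E.$$

A \emph{piece} is a component of the union of the closed edges with a given label. Every tile lies in a piece. Every edge lies in a tile, so every piece meets all orbits of edges, and $B$ acts transitively on the pieces. The stabilizer of a piece is contained in $N$. Two pieces that share a vertex have different labels.

\emph{Step 3: if a vertex $v$ lies in two pieces, then its stabilizer meets $N$ nontrivially.} Otherwise, equivariantly replace $v$ by a star that has one new edge for each piece containing $v$. The new edges have trivial stabilizers, and the new tree is minimal because $S$ is. Collapse all edges except one orbit of new edges. In the resulting tree the endpoints of any tile are at distance at most $2$. This contradicts Proposition \ref{tracks}(3).

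Since $Q\ne1$, there is more than one piece, so Step 3 proves (1). It also shows that pieces meet only at peripheral vertices. Fix an equivariant map $h$ from the vertices of $S$ to those of $T$.

\emph{Step 4: if an edge $e$ of $T$ separates two peripheral vertices of a piece $\alpha$, then there are tiles in $\alpha$ whose endpoints have $h$-images separated by arbitrarily many edges of $Ne$.} Let $H\le N$ be the stabilizer of $\alpha$. Let $T_\alpha$ be the $H$-tree obtained from $T$ by collapsing all edges outside $He$. The incidence graph of pieces and peripheral vertices is a $B$-tree. In it, equivariantly replace the vertex $\alpha$ by $T_\alpha$, and attach the edge that joined $\alpha$ to a peripheral vertex $p$ at the image of $p$ in $T_\alpha$. Then collapse all edges of the incidence graph.

The result is a $B$-tree $S'$ with one orbit of edges and trivial edge stabilizers, in which $\A$ is elliptic. Two peripheral subgroups fix distinct vertices of $S'$, so there is no global fixed point. Map the vertices of $\alpha$ to $T_\alpha\subset S'$ using $h$, and extend equivariantly. Every tile has a translate in $\alpha$, so the claim follows from Proposition \ref{tracks}(3).

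\emph{Step 5: proof of (2).} Realize $\gamma$ in $S$ and cut it into maximal subarcs $\gamma_1,\dots,\gamma_r$ that each lie in one piece. Their endpoints are peripheral. The arc $\Psi^k(\gamma_t)$ is nondegenerate and has label $\lambda(\gamma_t)c^k$. Consecutive labels differ, so these arcs concatenate without cancellation to form $\Psi^k(\gamma)$.

The edge $e$ separates the endpoints of some $\gamma_t$ in $T$. Let $\alpha$ be the piece containing $\gamma_t$. By Step 4, choose a tile $\tau\subset\alpha$ whose endpoints have images separated by at least $C_h+2$ edges of $Ne$. For large $k$, the arc $\Psi^k(\gamma_t)$ contains a translate $b_k\tau$. Comparing labels, the image of $b_k$ in $Q$ is $\lambda(\alpha)c^k\lambda(\alpha)^{-1}$. By bounded cancellation, $\Psi^k(\gamma)$ crosses at least two edges of $Nb_ke$ in $T$. Only finitely many $N$-orbits are crossed, so $c$ has finite order. Hence $c=1$ and $b_k\in N$.
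\end{proof}

\section{Null sequences}\label{sequences}

Fix $q\in X$, and let $\Omega$ be the bounded set $\{\Phi\in Aut(F):d(\Phi q,q)\le1\}$.

\begin{thm}\label{null}
A null sequence takes only finitely many values.
\end{thm}

Throughout this section we assume that the theorem is false.

\subsection{A minimal counterexample}\label{setup}

Say that a null sequence \emph{moves} a free factor $B$ if its terms preserve the conjugacy class of $B$ and have pairwise distinct restrictions in $Out(B)$. By assumption, some null sequence moves $F$. Choose $B$ of least rank that is moved by a null sequence. Then choose a proper free factor system $\A$ of $B$ that is maximal among those preserved by a null sequence moving $B$. Let $(\phi_k)$ be such a sequence.

These properties survive passing to a subsequence. They also survive replacing $(\phi_k)$ by $(\phi_k^{-1}\phi_{l(k)})$, provided the indices $l(k)>k$ are chosen so that the restrictions to $B$ stay distinct. We use the two operations to normalize the sequence.

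First we arrange that each $\phi_k$ fixes each class in $\A$. By the minimality of $B$, the restrictions to a factor of $\A$ take finitely many values, so we may arrange that they are trivial. Next choose lifts $\Phi_k\in Aut(F)$ that preserve $B$. If $\A$ has a factor of rank at least $2$, fix one such factor $A\le B$ and choose the lifts to be the identity on $A$. Finally, by a diagonal argument, we may arrange that
\begin{equation}\label{converge}
\text{for each $i$, $\Phi_k$ acts trivially on $F/K_i$ for all large $k$.}
\end{equation}

By Corollary \ref{axes} and (\ref{converge}), $\Phi_k$ acts trivially on $H_1(F)$ for large $k$. Discard the other terms. Since $Out(B)$ acts faithfully on $H_1(B)$ in ranks $1$ and $2$, the rank of $B$ is at least $3$. Put
$$V_j=\{1\}\cup\{\Phi_k^{\pm1}:k\ge j\},\qquad\Lambda_j=\langle V_j\rangle.$$
Write $V_j^m$ for the set of products of $m$ elements of $V_j$. For each $m$,
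\begin{equation}\label{small}
\sup\{d(\Phi q,q):\Phi\in V_j^m\}\longrightarrow0\quad\text{as }j\to\infty.
\end{equation}
If $\A$ is not sporadic, then by Theorem \ref{irreducible} and the maximality of $\A$, every $\Lambda_j$ contains an element whose restriction to $B$ is fully irreducible relative to $\A$.

We use a basis of $F$ that contains a basis of $B$ and bases of representatives of the classes in $\A$, including $A$ when it is defined.

\subsection{Null sequences do not twist}

\begin{prop}\label{notsporadic}
$\A$ is not sporadic.
\end{prop}

\begin{proof}
Suppose that it is. Since $B$ has rank at least $3$, the factor $A$ is defined, and Corollary \ref{anchored} applies to $\Lambda_1\cap\Omega$.

We begin with an observation. Let $u:\Lambda_1\to F$ be a homomorphism or an antihomomorphism. Suppose that $\sz{\partial w}$ is bounded for $w$ in $U=u(\Lambda_1\cap\Omega)$, and that $U$ has finite image in every $F/N_i$. Then $u(\Phi_k)=1$ for large $k$. Indeed, by (\ref{small}) and Lemma \ref{commute}, the elements $u(\Phi_k)$ with $k$ large commute, so they lie in a cyclic group. This group embeds in some $F/N_i$, so it has finite intersection with $U$. By (\ref{small}), any prescribed number of powers of $u(\Phi_k)$ lie in $U$ when $k$ is large. So $u(\Phi_k)=1$.

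Suppose first that $B=A*\langle x\rangle$. Every $\Phi\in\Lambda_1$ fixes $A$ pointwise and acts trivially on homology, so $\Phi(x)=u\,x\,v$ with $u,v\in A$. Here $u$ is an antihomomorphism and $v$ is a homomorphism. For a basis element $a$ of $A$,
$$\partial_a\Phi(x)=\partial_au+ux\,\partial_av.$$
The automorphism of $\N$ that changes the sign of $x$ fixes the first summand and negates the second. So Corollary \ref{anchored} gives the hypotheses of the observation for both $u$ and $v$. Thus $\Phi_k$ is the identity on $B$ for large $k$, a contradiction.

Now suppose that $B=A*A'$ and $\A=\{[A],[A']\}$. Every $\Phi\in\Lambda_1$ acts on $A'$ as conjugation by an element $g$. Since $A$ and $gA'g^{-1}$ generate $B$, we have $g=uv$ with $u\in A$ and $v\in A'$. Again $u$ is an antihomomorphism. Fix $1\ne b\in A'$. The reduced word $\Phi(b)$ begins with $u$, and
$$\partial_a\Phi(b)=(1-\Phi(b))\,\partial_au$$
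for each basis element $a$ of $A$. So the observation applies, and $u(\Phi_k)=1$ for large $k$. If $A'$ is cyclic, it follows that $\Phi_k$ is the identity on $B$. Otherwise exchange the roles of $A$ and $A'$, using the lifts that are the identity on $A'$, to see that $v(\Phi_k)=1$ as well. In either case we have a contradiction.
\end{proof}

\subsection{Some peripheral factor is not cyclic}

\begin{prop}\label{notcyclic}
$\A$ has a factor of rank at least $2$.
\end{prop}

\begin{proof}
Suppose not. Let $x_1,\dots,x_r$ be the basis of $B$, so that each factor of $\A$ is generated by one of these letters. Let $u=[x_1,x_2]$ and $N=[B,B]$. Since $r\ge3$, the axis of $u$ is a test path. By Corollary \ref{axes}, there is a bound $D_0$ for the diameter of the image in $\Z^r=B/N$ of the axis of $\Phi(u)$, for $\Phi\in\Lambda_1\cap\Omega$.

Let $M>2D_0+10$ be a power of $2$. Let $G$ be the Cayley graph of $(\Z/M)^r$, and let $K=\pi_1(G)\le B$. The element $u$ is represented by a square in $G$. Let $G_0\subset G$ be the box of radius $D_0+1$ about the origin. It lifts to the Cayley graph of $\Z^r$, so $\pi_1(G_0)\le N$.

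By (\ref{converge}), $\Lambda_j$ acts trivially on $H_1(K;\Z/2)$ for large $j$. For $\Phi\in\Lambda_j\cap\Omega$, the immersed loop in $G$ that represents $\Phi(u)$ then crosses the edges of the square. So it lies in $G_0$.

We extend this to all of $\Lambda_j$. Let $m_0$ bound the length of chains of free factor systems of $K$, and take $j$ so large that $V_j^{m_0+1}\subset\Omega$. Let $\mathcal F_m$ be the smallest free factor system of $K$ that carries $\Phi(u)$ for all $\Phi\in V_j^m$. These systems increase with $m$, so $\mathcal F_m=\mathcal F_{m+1}$ for some $m\le m_0$. Each element of $V_j$ takes $\mathcal F_m$ into $\mathcal F_{m+1}$. Hence $\mathcal F_m$ is $\Lambda_j$-invariant, and it is carried by $G_0$. So for every $\Phi\in\Lambda_j$, the loop representing $\Phi(u)$ lies in $G_0$.

Take $\Psi\in\Lambda_j$ whose restriction to $B$ is fully irreducible relative to $\A$. The axes of the elements $\Psi^k(u)$ cross a bounded number of $N$-orbits of edges in the Cayley tree of $B$. The same is true in the Grushko tree obtained by collapsing the peripheral edges. By Proposition \ref{pieces}(1), $[B,B]$ contains a nontrivial power of a basis element, which is absurd.
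\end{proof}

So $A$ is defined, and Corollary \ref{anchored} applies to $\Lambda_1\cap\Omega$. Together with (\ref{residual}) and (\ref{converge}), it shows that
\begin{equation}\label{trivial}
\text{for each $i$, $\Lambda_j$ acts trivially on $F/N_i$ for all large $j$.}
\end{equation}

\subsection{Short words suffice}

Fix a Grushko tree $T$ for $(B,\A)$ and an oriented edge $e$ of $T$. Let $p$ be the vertex fixed by $A$. For $w\in B$ define
$$\chi(w)=\sum\pm g\in\Z B,$$
where the sum is over those $g$ for which the arc $[p,wp]$ crosses $ge$, and the sign records the direction of crossing. Then $\chi(vw)=\chi(v)+v\chi(w)$. It follows that
\begin{equation}\label{chi}
\chi(w)=\sum_{x_s\in B}\partial_sw\,\chi(x_s).
\end{equation}
An element $\Phi\in\Lambda_1$ takes the arc $[p,wp]$ to $[p,\Phi(w)p]$.

The fully irreducible elements of $\Lambda_j$ may be very long words in $V_j$, so they may move $q$ far. The next lemma replaces them by short words. It is a linear version of the escape from subvarieties of Eskin, Mozes and Oh \cite{emo}.

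\begin{lem}\label{short}
Let $1\neq w\in B$ and $i\ge1$. There is an $m$ such that the following hold for all large $j$.
\begin{enumerate}
\item The supports of the entries of $\partial\Phi(w)$, for $\Phi\in\Lambda_j$, lie in finitely many cosets of $N_i$.
\item Let $C$ be a coset of $N_i$. If the support of $\chi(\Phi w)$ has at least two elements in $C$ for some $\Phi\in\Lambda_j$, then it does for some $\Phi\in V_j^m$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the following remark twice. Suppose that $\Lambda_j$ acts semilinearly on a vector space over a division ring, that $x\ne0$, and that $V_j^mx$ lies in a subspace of dimension $m$. Then the span of $V_j^mx$ contains $\Lambda_jx$. Indeed, the spans of $V_j^lx$ for $0\le l\le m$ increase, so two consecutive ones agree, and that span is invariant.

Order the quotients of the lower central series of $F$. This gives a bi-invariant order on $F$, different from the order of Section \ref{determinants}. It is preserved by $\Lambda_1$, which acts trivially on $H_1(F)$ and hence on these quotients. Write $N=N_i$. Then $\Lambda_1$ acts on the Malcev--Neumann division ring $\mathcal D=\mathbb Q((N))$ of series with well-ordered support.

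Let $L=(\Z F)^n$, regarded as a free left $\Z N$-module. The rule $c\mapsto\Phi(c)J(\Phi)$ defines a semilinear action on $L$, and hence on $\mathcal D\otimes_{\Z N}L$. It takes $x=\partial w$ to $\partial\Phi(w)$. By Corollary \ref{anchored}(2), there is a finite set of cosets of $N$ that supports $\Phi x$ for all $\Phi\in\Lambda_1\cap\Omega$. The vectors supported on these cosets form a subspace of some finite dimension $m_1$. For large $j$ we have $V_j^{m_1}\subset\Omega$, and the remark gives (1).

For (2) write $C=N\sigma$. By (\ref{chi}) there is a $\Z N$-linear map $\ell:L\to\Z N$ such that the part of $\chi(\Phi w)$ supported in $C$ is $\ell(\Phi x)\sigma$. Let $\delta:\Z N\to\Z[N^3]$ be induced by the diagonal. The nonzero coefficients of $a=\ell(\Phi x)$ are $\pm1$. So $a$ has at most one term if and only if
\begin{equation}\label{cubic}
a\otimes a\otimes a-\delta(a)=0.
\end{equation}
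Order $N^3$ lexicographically and let $\mathcal D_3=\mathbb Q((N^3))$. The group $\Lambda_1$ acts diagonally and semilinearly on the $\mathcal D_3$-vector space
$$\big(\mathcal D_3\otimes_{\Z[N^3]}(L\otimes_\Z L\otimes_\Z L)\big)\oplus\big(\mathcal D_3\otimes_{\Z N}L\big),$$
where the second summand is formed using $\delta$. By (1), the $\Lambda_j$-orbit of $y=(x\otimes x\otimes x,\,x)$ lies in a subspace of dimension $m=m_1^3+m_1$. The left side of (\ref{cubic}) is the value at $\Phi y$ of a linear functional. By the remark, if this functional vanishes on $V_j^my$, then it vanishes on $\Lambda_jy$.
\end{proof}

\subsection{Jumps accumulate}

We return to the order of Section \ref{determinants}. Fix $w\in B$ with $\chi(w)\ne0$.

\begin{prop}\label{accumulate}
For every $r\ge0$ there are $\Theta\in\Lambda_1$ with $d(\Theta q,q)<1$, and integers $i,j\ge1$, with the following property. For every $\Phi\in\Lambda_j$, the element $\chi(\Phi\Theta w)$ is nonzero and has at least $r$ jumps smaller than $i$.
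\end{prop}

\begin{proof}
The Fox derivative of an element of $N_{l+1}=[K_l,K_l]$ vanishes in $\Z[F/K_l]$. So if $\Phi\in\Lambda_1$ acts trivially on $F/N_{l+1}$ and $v\in B$, then
\begin{equation}\label{persist}
\chi(\Phi v)\ \text{and}\ \chi(v)\ \text{have the same image in}\ \Z[F/K_l].
\end{equation}
For $r=0$, take $\Theta=1$ and $i=1$. Choose $l$ so that the support of $\chi(w)$ embeds in $F/K_l$, and use (\ref{trivial}) and (\ref{persist}).

Suppose that $\Theta$, $i$ and $j$ are given for $r$, and put $v=\Theta(w)$. We are free to increase $j$. So we may assume that $\Lambda_j$ acts trivially on $F/N_i$, that Lemma \ref{short} holds for $v$ and $i$ with constant $m$, and, by (\ref{small}), that $d(\Phi\Theta q,q)<1$ for all $\Phi\in V_j^m$. Let $\Sigma\subset F/N_i$ be the finite set of cosets that meet the support of $\chi(\Phi v)$ for some $\Phi\in\Lambda_j$. Let $C$ be its largest element.

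Choose $\Phi'\in\Lambda_j$ such that the support of $\chi(\Phi'v)$ contains some $g\in C$. Then the arc $\gamma=[p,\Phi'(v)p]$ crosses $ge$. Choose $\Psi\in\Lambda_j$ whose restriction to $B$ is fully irreducible relative to $\A$, and put $N=B\cap N_i$. The group $B/N$ is nontrivial and torsion-free, and $\Psi$ acts trivially on it. Formula (\ref{chi}) holds for every orbit of edges, so by Lemma \ref{short}(1) the arcs $\Psi^k(\gamma)$ together cross finitely many $N$-orbits of edges. By Proposition \ref{pieces}(2), one of them crosses two edges of $Nge$. In other words, the support of $\chi(\Psi^k\Phi'v)$ has two elements in $C$. By Lemma \ref{short}(2), there is $\Xi\in V_j^m$ such that the support of $\chi(\Xi v)$ contains distinct elements $g_1,g_2\in C$.

Put $\Theta'=\Xi\Theta$, so that $d(\Theta'q,q)<1$. Using (\ref{residual}), choose $l\ge i$ so that the support of $\chi(\Xi v)$ embeds in $F/K_l$ and $\Sigma$ embeds in $F/K_lN_i$. Put $i'=l+1$, and choose $j'\ge j$ so that $\Lambda_{j'}$ acts trivially on $F/N_{l+1}$.

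Let $\Phi\in\Lambda_{j'}$, and put $a=\chi(\Phi\Theta'w)=\chi(\Phi\Xi v)$. Since $\Phi\Xi\in\Lambda_j$, the element $a$ has at least $r$ jumps smaller than $i$, and its support lies over $\Sigma$. By (\ref{persist}), the support contains elements $g_1'\in g_1K_l$ and $g_2'\in g_2K_l$. By the choice of $l$, both lie in $C$, and they are distinct modulo $N_{l+1}$. Since $C$ is the largest element of $\Sigma$, the largest element $t$ of the support of $a$ also lies in $C$. So one of $g_1',g_2'$ lies in $tN_i\setminus tN_{l+1}$. This gives a jump of $a$ between $i$ and $l$, and $a$ has at least $r+1$ jumps smaller than $i'$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{null}]
If the theorem fails, take a minimal counterexample as in Section \ref{setup}. By Propositions \ref{notsporadic} and \ref{notcyclic}, the system $\A$ is not sporadic and has a factor of rank at least $2$. By Corollary \ref{anchored}(1) and (\ref{chi}), $\sz{\chi(\Theta w)}$ is bounded for $\Theta\in\Lambda_1\cap\Omega$. By Proposition \ref{jumps}, the nonzero elements among these have a bounded number of jumps. This contradicts Proposition \ref{accumulate}, applied with $\Phi=1$.
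\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be the space of Section \ref{space}, and let $q\in X$. Suppose that for every $\epsilon>0$ infinitely many elements of $Out(F_n)$ move $q$ by less than $\epsilon$. Then there is a null sequence of distinct elements, contrary to Theorem \ref{null}. So for some $\epsilon>0$ only finitely many do. Every other element takes the open ball of radius $\epsilon/2$ about $q$ off itself.
\end{proof}

\begin{thebibliography}{99}

\bibitem{al} E. Andruchow and G. Larotonda, \emph{Nonpositively curved metric in the positive cone of a finite von Neumann algebra}, J. London Math. Soc. 74 (2006).

\bibitem{ba} F. Ben Aribi, \emph{Fuglede--Kadison determinants over free groups and Lehmer's constants}, arXiv:2202.03877.

\bibitem{bafh} F. Ben Aribi, S. Friedl and G. Herrmann, \emph{The leading coefficient of the $L^2$-Alexander torsion}, arXiv:1806.10965.

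\bibitem{bfh0} M. Bestvina, M. Feighn and M. Handel, \emph{Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. 7 (1997).

\bibitem{bfh1} M. Bestvina, M. Feighn and M. Handel, \emph{The Tits alternative for $Out(F_n)$ I: Dynamics of exponentially-growing automorphisms}, Ann. of Math. 151 (2000).

\bibitem{bfh2} M. Bestvina, M. Feighn and M. Handel, \emph{The Tits alternative for $Out(F_n)$ II: A Kolchin type theorem}, Ann. of Math. 161 (2005).

\bibitem{bh92} M. Bestvina and M. Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. 135 (1992).

\bibitem{bhl} L. Bowen, B. Hayes and Y. Lin, \emph{A multiplicative ergodic theorem for von Neumann algebra valued cocycles}, arXiv:2006.13293.

\bibitem{br91} M. R. Bridson, \emph{Geodesics and curvature in metric simplicial complexes}, in Group Theory from a Geometrical Viewpoint, World Scientific, 1991.

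\bibitem{br11} M. R. Bridson, \emph{The rhombic dodecahedron and semisimple actions of $Aut(F_n)$ on CAT(0) spaces}, Fund. Math. 214 (2011).

\bibitem{bh99} M. R. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{brown} L. G. Brown, \emph{Lidskii's theorem in the type II case}, in Geometric Methods in Operator Algebras (Kyoto, 1983), Longman, 1986.

\bibitem{clay} M. Clay, \emph{$\ell^2$-torsion of free-by-cyclic groups}, arXiv:1509.09258.

\bibitem{dsz} K. Dykema, F. Sukochev and D. Zanin, \emph{Algebras of log-integrable functions and operators}, Complex Anal. Oper. Theory 10 (2016).

\bibitem{emo} A. Eskin, S. Mozes and H. Oh, \emph{On uniform exponential growth for linear groups}, Invent. Math. 160 (2005).

\bibitem{fp} E. Formanek and C. Procesi, \emph{The automorphism group of a free group is not linear}, J. Algebra 149 (1992).

\bibitem{fm} S. Francaviglia and A. Martino, \emph{Stretching factors, metrics and train tracks for free products}, Illinois J. Math. 59 (2015).

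\bibitem{fms} S. Francaviglia, A. Martino and D. Syrigos, \emph{On the action of relatively irreducible automorphisms on their train tracks}, arXiv:2108.01680.

\bibitem{ge} S. M. Gersten, \emph{The automorphism group of a free group is not a CAT(0) group}, Proc. Amer. Math. Soc. 121 (1994).

\bibitem{gwy} S. Gong, J. Wu and G. Yu, \emph{The Novikov conjecture, the group of volume preserving diffeomorphisms and Hilbert--Hadamard spaces}, Geom. Funct. Anal. 31 (2021).

\bibitem{gl} F. Grunewald and A. Lubotzky, \emph{Linear representations of the automorphism group of a free group}, Geom. Funct. Anal. 18 (2009).

\bibitem{guerch} Y. Guerch, \emph{Aperiodicity properties of automorphism groups of free products}, arXiv:2601.03947.

\bibitem{gh} V. Guirardel and C. Horbez, \emph{Boundaries of relative factor graphs and subgroup classification for automorphisms of free products}, Geom. Topol. 26 (2022).

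\bibitem{hs} U. Haagerup and H. Schultz, \emph{Brown measures of unbounded operators affiliated with a finite von Neumann algebra}, Math. Scand. 100 (2007).

\bibitem{hm} M. Handel and L. Mosher, \emph{Subgroup decomposition in $Out(F_n)$}, Mem. Amer. Math. Soc. 264 (2020).

\bibitem{linnell} P. A. Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. 5 (1993).

\bibitem{liu} Y. Liu, \emph{Degree of $L^2$-Alexander torsion for 3-manifolds}, Invent. Math. 207 (2017).

\bibitem{long} D. D. Long, \emph{Constructing representations of braid groups}, Comm. Anal. Geom. 2 (1994).

\bibitem{mo} S. Morita, \emph{Abelian quotients of subgroups of the mapping class group of surfaces}, Duke Math. J. 70 (1993).

\bibitem{schick} T. Schick, \emph{$L^2$-determinant class and approximation of $L^2$-Betti numbers}, Trans. Amer. Math. Soc. 353 (2001).

\end{thebibliography}

\end{document}
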